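\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{theoremu}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathbb M}
\newcommand{\D}{\mathbb D}
\newcommand{\from}{\colon}
\newcommand{\isomto}{\overset{\cong}{\longrightarrow}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}

\title{The Dieudonn\'e crystals of finite flat group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

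\begin{document}

\begin{abstract}
Let $S$ be a scheme of characteristic $p>0$ which locally has a $p$-basis, for example a smooth variety over a perfect field, or the spectrum of an arbitrary field.
We determine the essential image of the crystalline Dieudonn\'e functor on finite flat group schemes over $S$: among torsion Dieudonn\'e crystals of projective dimension at most one, it is cut out by an explicit identity between the connection, Frobenius and Verschiebung.
We also show that the functor is fully faithful, with no normality or finiteness assumption on $S$.
Finally, we compare extensions of group schemes with extensions of their crystals, generalising Cartier's criterion for a differential form to be logarithmic.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Let $k$ be a perfect field of characteristic $p>0$.
Classical Dieudonn\'e theory identifies finite commutative group schemes of $p$-power order over $k$ with $W(k)$-modules of finite length, equipped with semilinear operators $F$ and $V$ such that $FV=VF=p$.
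Following a programme of Grothendieck, Berthelot, Breen and Messing \cite{BBM82} extended this construction to any base $S$ of characteristic $p$.
They attach a crystal $\D(G)$, with operators $F$ and $V$, to each finite flat group scheme or $p$-divisible group $G$ over $S$.
The two basic problems are then to decide when $\D$ is fully faithful, and to describe its essential image.

These problems become concrete when $S=\Spec R$ and $R$ has a $p$-basis $(t_i)_{i\in I}$.
Such a ring has a $p$-adic lift $C$, with a Frobenius lift $\sigma$ and derivations $\partial_i=\partial/\partial t_i$.
A Dieudonn\'e crystal then amounts to a \emph{Dieudonn\'e module}: a $C$-module $M$ with an integrable, quasi-nilpotent connection and horizontal maps
\[
F\from\sigma^*M\to M,\qquad V\from M\to\sigma^*M
\]
whose composites are both $p$.
Berthelot and Messing proved full faithfulness over normal bases of this kind \cite[Th\'eor\`eme 4.1.1]{BM90}.
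For $p$-divisible groups, the essential image is also known: every finite projective Dieudonn\'e module occurs.
This is due to de Jong \cite{dJ95} under finiteness assumptions on $R$, which later work has removed \cite{Lau18,ALB23}.

For finite flat group schemes, the analogous statement is false over every imperfect field.
For example, extensions of $\Z/p$ by $\mu_p$ give rise to logarithmic differential forms, whereas every closed form defines an extension of the corresponding Dieudonn\'e modules.
The known classifications therefore use objects with more structure than the crystal.
De Jong \cite{dJ93} gave one for groups killed by $p$, under smoothness assumptions on the base.
More recently, Madapusi and Mondal \cite{MM25} have classified finite flat group schemes over arbitrary $p$-adic bases by perfect prismatic $F$-gauges, and deduced descriptions in terms of objects related to windows and divided Dieudonn\'e crystals.

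Here we return to the original problem, and decide which of the classical crystals come from group schemes.
If $M$ is any module with connection, then the operator $\partial_i^p$ on $\sigma^*M$ is canonically divisible by $p$, even when $M$ has $p$-torsion.
We write $\Delta_i$ for the resulting operator `$\partial_i^p/p$', which is given by the explicit formula \eqref{eqn: Delta}.
A Dieudonn\'e module is called \emph{finite} if it is killed by a power of $p$ and is the cokernel of an injective map of finite projective $C$-modules.
Over a field, this just means that it has finite length.

\begin{theoremu}[\ref{theo: main}]
Let $R$ be an $\F_p$-algebra with a $p$-basis $(t_i)_{i\in I}$.
The Dieudonn\'e functor is an exact anti-equivalence from finite flat group schemes of $p$-power order over $R$ onto the category of finite Dieudonn\'e modules $M$ such that
\[
\partial_i^p=F\circ\Delta_i\circ V\from M\to M\qquad\text{for all }i\in I.
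\]
\end{theoremu}

There is no restriction on $p$ or on the exponent of the groups, the $p$-basis may be infinite, and $R$ need not be normal or Noetherian.
The result globalises to schemes which locally have a $p$-basis (Corollary \ref{cor: global}).
We prove nothing about other bases, such as singular varieties.

The identity in the theorem is not new.
For a local field, it was introduced by Lazda \cite[\S6.2]{Laz26} as the condition for a Dieudonn\'e module to define an $F$-gauge in the sense of Dodd \cite{Dod22}.
Lazda calls such modules \emph{gauge-like}, proves that the module of a group scheme is gauge-like, and gives an example of a module which is not.
Modulo $p$, the identity is a relative of Katz's formula for the $p$-curvature of a Gauss--Manin connection \cite[Theorem 3.2]{Kat72}.
Our main contribution is that this necessary condition is also sufficient.

The proof has two steps.
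First we descend $M$ along $\sigma$, which turns the above identity of order $p$ into one of order $1$.
This is a form of Shiho's Frobenius descent to $p$-connections \cite{Shi15}, which is applied to gauges in \cite[\S2]{Laz26}; we give a short construction valid for any $p$-basis.
The first order identity says that the connection is a fixed point of a certain semilinear affine operator.
We then lift this fixed point to a free module, by solving Artin--Schreier equations over a strict henselisation of $R$, and so reduce to the case of $p$-divisible groups.
Resolving torsion objects by free ones is a standard device, see \cite[\S2.3]{Kis06} and, for modules with connection in mixed characteristic, \cite{Kim15}.
The construction of connections as fixed points goes back to Faltings \cite[\S7]{Fal99}, and the use of Artin--Schreier equations for this purpose to Vasiu \cite{Vas13}.

The same method measures how far the functor is from being an equivalence.
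Frobenius descent produces a module $N$ with $\sigma^*N\cong M$, and maps $f\from N\to M$ and $v\from M\to N$ which descend $V$ and $F$.

\begin{theoremu}[\ref{theo: ext}]
Let $G$ and $H$ be finite flat group schemes of $p$-power order over $R$, with Dieudonn\'e modules $M'$ and $M$ respectively.
There is an exact sequence
\[
0\to\Ext^1(G,H)\to\Ext^1(M,M')\to\bigoplus_{i\in I}\Hom_C\bigl(N/vM,\ \ker(f\from N'\to M')\bigr),
\]
and the last map is surjective if $R$ is Noetherian and strictly henselian.
\end{theoremu}

\subsection*{Overview}

In \S\ref{sec: modules} we fix our conventions on Dieudonn\'e modules, define the operators $\Delta_i$, and show that the identity is necessary.

In \S\ref{sec: descent} we construct the Frobenius descent of a torsion Dieudonn\'e module, and rewrite the identity in terms of it.

In \S\ref{sec: pdiv} we recall the classification of $p$-divisible groups, and deduce full faithfulness for finite flat group schemes.

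In \S\ref{sec: image} we lift connections to free modules and prove the main theorem.

Finally, in \S\ref{sec: ext} we treat extensions and truncated Barsotti--Tate groups.

\subsection*{Notations and conventions}

\begin{itemize}
\item
We write $\Lambda$ for the set of finitely supported functions $\nu\from I\to\{0,\ldots,p-1\}$, and $e_i\in\Lambda$ for the characteristic function of $i$.
\item
Throughout, $R$ is an $\F_p$-algebra with a $p$-basis $(t_i)_{i\in I}$.
This means that $R$, viewed as a module over itself via Frobenius, is free on the monomials $t^\nu$ for $\nu\in\Lambda$.
In particular, $R$ is reduced.
The same elements form a $p$-basis of any filtered colimit of \'etale $R$-algebras.
\item
A \emph{finite group} over $R$ is a commutative, finite locally free group scheme of $p$-power order.
\item
A \emph{torsion} module is one which is killed by a power of $p$.
`Almost all' means `all but finitely many'.
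\end{itemize}

\section{Dieudonn\'e modules over rings with a \texorpdfstring{$p$}{p}-basis}
\label{sec: modules}

We use the following facts from \cite[\S\S1.1--1.3]{BM90}.
There is a $p$-complete, $p$-torsion free ring $C$ with $C/p=R$.
After choosing lifts $t_i\in C$ of the $p$-basis, there is a unique Frobenius lift $\sigma$ with $\sigma(t_i)=t_i^p$, and $\Omega^1_{C/p^n}$ is free on the ${\rm d}t_i$.
We write $\partial_i$ for the dual derivations of $C$.
They commute with each other, and
\begin{equation}
\label{eqn: chain}
\partial_i\sigma(c)=pt_i^{p-1}\sigma(\partial_ic).
\end{equation}
All of these data extend uniquely to filtered colimits of \'etale $R$-algebras.

Since $C/p^n$ is free over itself via $\sigma$, with basis the $t^\nu$, we have
\[
\sigma^*N=C\otimes_{\sigma,C}N=\bigoplus_{\nu\in\Lambda}t^\nu\otimes N
\]
for any torsion $C$-module $N$.
In particular, $\sigma^*$ is exact and faithful on torsion modules.

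\subsection{The Dieudonn\'e functor}

Let $M$ be a $C$-module which is either torsion or finite projective.
A \emph{connection} on $M$ is a family of additive maps $\partial_i\from M\to M$ such that $\partial_i(cm)=\partial_i(c)m+c\,\partial_im$, and such that for each $m\in M$ and $n\geq1$ we have $\partial_im\in p^nM$ for almost all $i$.
It is \emph{integrable} if the $\partial_i$ commute, and \emph{quasi-nilpotent} if each $\partial_i$ is locally nilpotent on $M/p$.
The induced connection on $\sigma^*M$ is given by
\[
\partial_i(c\otimes m)=\partial_ic\otimes m+pct_i^{p-1}\otimes\partial_im.
\]

\begin{definition}
A Dieudonn\'e module over $R$ is such a module $M$, together with an integrable, quasi-nilpotent connection, and horizontal $C$-linear maps $F\from\sigma^*M\to M$ and $V\from M\to\sigma^*M$ satisfying $FV=p$ and $VF=p$.
We call it \emph{torsion} or \emph{projective} if the underlying module is so.
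We call it \emph{finite} if it is torsion, and the underlying module is the cokernel of an injective map of finite projective $C$-modules.
\end{definition}

Evaluation on the thickenings $C/p^n\to R$ identifies crystals on $\Spec R$ with modules carrying an integrable, quasi-nilpotent connection \cite[\S1.3]{BM90}.
We will pass freely between the two languages.

\begin{lemma}
\label{lemma: finite}
\leavevmode
\begin{enumerate}
\item Finiteness of a torsion Dieudonn\'e module is preserved by base change, and can be checked \'etale locally on $\Spec R$.
\item If $M$ is finite, then the kernel $P'$ of any surjection $P\to M$ from a finite projective $C$-module is finite projective. If the surjection is a morphism of Dieudonn\'e modules, then $P'$ is a Dieudonn\'e submodule of $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
A map of finite projective modules which is bijective after inverting $p$ stays injective after base change to any $p$-torsion free ring.
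This proves stability under base change.
The first claim of (2) is Schanuel's lemma.
For the second, base change along $\sigma$ shows that $\sigma^*P'=\ker(\sigma^*P\to\sigma^*M)$, so $F$ and $V$ restrict to $P'$.
The connection also restricts, since $P'\supset p^nP$ for some $n$.

Now suppose that $M$ is killed by $p^n$ and is finite \'etale locally.
Then $M$ is finitely generated, so there is a surjection $P\to M$ from a finite free module.
Its kernel $P'$ is $p$-complete and $p$-torsion free, and is therefore finite projective as soon as $P'/p$ is finite projective over $R$.
But $P'/p=\ker(P/p^{n+1}\to M)/p$, and the formation of this module commutes with \'etale base change.
So the required property can be checked \'etale locally, where it holds by (2).
\end{proof}

For a finite or $p$-divisible group $G$ over $R$, let $\M(G)$ be the Dieudonn\'e module of the contravariant crystal $\D(G)$.
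Its formation commutes with base change, and it has the following properties.
\begin{enumerate}
\item[(D1)] If $G$ is $p$-divisible, then $\M(G)$ is projective \cite[\S3.3]{BBM82}.
\item[(D2)] Zariski locally, any finite group $G$ is the kernel of an isogeny $G_0\to G_1$ of $p$-divisible groups \cite[Th\'eor\`eme 3.1.1]{BBM82}. For any such isogeny, $\M(G)$ is the cokernel of $\M(G_1)\to\M(G_0)$ \cite[\S3.3]{BBM82}.
\item[(D3)] Over a perfect field, $\M$ is the classical Dieudonn\'e functor up to a Frobenius twist \cite[\S4.2]{BBM82}, and is hence an exact anti-equivalence.
\end{enumerate}
By (D2) and Lemma \ref{lemma: finite}, the Dieudonn\'e module of a finite group is finite.

\subsection{Gauge-like modules}

For $0\leq j\leq p-1$, define polynomials
\[
A_j(X)=\prod_{a=j+1}^{p-1}(a+X),\qquad B_j(X)=\prod_{a=1}^{j}(a+X).
\]
Their constant terms are prime to $p$.

\begin{lemma}
\label{lemma: pth power}
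Fix $i\in I$.
Let $N$ be a torsion $C$-module, and $\partial_i$ an operator on $\sigma^*N$ satisfying the Leibniz rule.
Suppose that $\partial_i(1\otimes x)=t_i^{p-1}\otimes\theta x$ for an additive map $\theta\from N\to N$.
Then for $\nu\in\Lambda$ and $j=\nu_i$, we have
\[
\partial_i^p(t^\nu\otimes x)=t^\nu\otimes A_j(t_i\theta)\,\theta\,B_j(t_i\theta)x.
\]
\end{lemma}

\begin{proof}
Since $t_i^p=\sigma(t_i)$, the Leibniz rule gives
\[
\partial_i(t^\nu\otimes x)=
\begin{cases}
t^{\nu-e_i}\otimes(j+t_i\theta)x& j\geq1,\\
t^{\nu+(p-1)e_i}\otimes\theta x& j=0.
\end{cases}
\]
Now apply the first formula $j$ times, the second once, and the first a further $p-1-j$ times.
\end{proof}

If $M$ is a torsion module with connection, then the lemma applies to $\sigma^*M$ with $\theta=p\partial_i$.
We therefore define $\Delta_i\from\sigma^*M\to\sigma^*M$ by
\begin{equation}
\label{eqn: Delta}
\Delta_i(t^\nu\otimes m)=t^\nu\otimes A_j(pt_i\partial_i)\,\partial_i\,B_j(pt_i\partial_i)m,\qquad j=\nu_i.
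\end{equation}
This operator is functorial in $M$, commutes with \'etale base change, and satisfies $p\Delta_i=\partial_i^p$.
In the language of arithmetic differential operators, it is $(p-1)!\,\partial_i^{[p]}$.

\begin{definition}
Following \cite[\S6.2]{Laz26}, a torsion Dieudonn\'e module is called \emph{gauge-like} if $\partial_i^p=F\Delta_iV$ for all $i\in I$.
\end{definition}

For an arbitrary torsion Dieudonn\'e module, horizontality of $V$ gives
\begin{equation}
\label{eqn: killed}
p(\partial_i^p-F\Delta_iV)=p\partial_i^p-F\partial_i^pV=0.
\end{equation}
The next lemma is proved as in \emph{loc.\ cit.}

\begin{lemma}
\label{lemma: necessary}
If $G$ is a finite group over $R$, then $\M(G)$ is gauge-like.
\end{lemma}

\begin{proof}
The question is local, so by (D1) and (D2) we may assume that $\M(G)$ is a quotient of $P/p^n$ for a projective Dieudonn\'e module $P$.
By \eqref{eqn: killed}, the operator $\partial_i^p-F\Delta_iV$ on $P/p^{n+1}$ takes values in $p^nP/p^{n+1}P$.
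Hence it vanishes on $P/p^n$, and so on $\M(G)$.
\end{proof}

\section{Frobenius descent}
\label{sec: descent}

\subsection{Descending a Dieudonn\'e module}

Let $M$ be a torsion module with an integrable, quasi-nilpotent connection.
The operators $\vartheta_i=t_i\partial_i$ commute with each other.
For $\nu\in\Lambda$, let $M_\nu\subset M$ be the subgroup on which every $\vartheta_i-\nu_i$ is locally nilpotent.
By \eqref{eqn: chain} we have
\[
\vartheta_i(\sigma(c)x)=p\sigma(\vartheta_ic)x+\sigma(c)\vartheta_ix,
\]
so $M_0$ is stable under multiplication by $\sigma(C)$.

\begin{definition}
The \emph{descent} of $M$ is the group $N=M_0$, with $C$ acting via $\sigma$.
\end{definition}

\begin{proposition}
\label{prop: descent}
The map $\Phi\from\sigma^*N\to M$ given by $c\otimes x\mapsto cx$ is an isomorphism, which takes $t^\nu\otimes N$ onto $M_\nu$.
There are unique additive maps $\theta_i\from N\to N$ such that
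\begin{equation}
\label{eqn: theta}
\partial_i\Phi(1\otimes x)=\Phi(t_i^{p-1}\otimes\theta_ix).
\end{equation}
\end{proposition}

\begin{proof}
We have $\prod_{a=0}^{p-1}(\vartheta_i-a)=t_i^p\partial_i^p$.
On $M/p$, the operator $\partial_i$ commutes with $t_i^p$, so this product is locally nilpotent there, and hence also on $M$.
The polynomials $X-a$ are pairwise comaximal over $\Z/p^n$.
So for each $i$, the group $M$ is the direct sum over $a$ of the subgroups on which $\vartheta_i-a$ is locally nilpotent.
These decompositions are compatible with each other, and any given element of $M$ is killed by almost all $\vartheta_i$.
It follows that $M=\bigoplus_{\nu\in\Lambda}M_\nu$.

Both $t_i$ and $\partial_i$ commute with $\vartheta_l$ for $l\neq i$, and
\[
\vartheta_it_i=t_i(\vartheta_i+1),\qquad\vartheta_i\partial_i=\partial_i(\vartheta_i-1).
\]
If $\nu_i\leq p-2$, we therefore have maps $t_i\from M_\nu\to M_{\nu+e_i}$ and $\partial_i\from M_{\nu+e_i}\to M_\nu$.
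Each of their two composites is the sum of the unit $\nu_i+1$ and a locally nilpotent operator, so both maps are bijective.
By induction, $t^\nu\from M_0\to M_\nu$ is bijective for all $\nu$, which proves the first claim.
Finally, $p$ is nilpotent on $M$, so $\partial_i$ maps $M_0$ into $M_{(p-1)e_i}$.
This gives $\theta_i$.
\end{proof}

Descent is functorial for horizontal maps, and it is exact since $\sigma^*$ is exact and faithful.
By \eqref{eqn: chain} and \eqref{eqn: theta}, the $\theta_i$ satisfy
\begin{equation}
\label{eqn: pLeibniz}
\theta_i(cx)=p\partial_i(c)x+c\,\theta_ix.
\end{equation}
On the summand $t^\nu\otimes M$ of $\sigma^*M$, the operator $\vartheta_i$ acts as $\nu_i+p\vartheta_i$.
So the descent of $\sigma^*M$ is $1\otimes M\cong M$, with operators $p\partial_i$.

Now let $M$ be a torsion Dieudonn\'e module.
Then $V$ and $F$ descend to $C$-linear maps $f\from N\to M$ and $v\from M\to N$, with $fv=p$ and $vf=p$, such that
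\begin{equation}
\label{eqn: FV}
V=(\sigma^*f)\Phi^{-1},\qquad F=\Phi(\sigma^*v),
\end{equation}
and
\begin{equation}
\label{eqn: intertwine}
f\theta_i=p\partial_if,\qquad\theta_iv=pv\partial_i.
\end{equation}

\begin{definition}
The \emph{defect} of $M$ is the family of maps $\epsilon_i=\theta_i-v\partial_if\from N\to N$.
\end{definition}

The defect is functorial in $M$.
Each $\epsilon_i$ is $C$-linear by \eqref{eqn: pLeibniz}, and satisfies $f\epsilon_i=0$ and $\epsilon_iv=0$ by \eqref{eqn: intertwine}.

\begin{proposition}
\label{prop: first order}
A torsion Dieudonn\'e module is gauge-like if and only if its defect vanishes.
\end{proposition}

\begin{proof}
By \eqref{eqn: intertwine}, the maps $f$ and $v$ intertwine $t_i\theta_i$ on $N$ with $pt_i\partial_i$ on $M$.
Combining this with \eqref{eqn: Delta}, \eqref{eqn: FV} and Lemma \ref{lemma: pth power}, we find that
\[
(\partial_i^p-F\Delta_iV)\Phi(t^\nu\otimes x)=\Phi\bigl(t^\nu\otimes A_j(t_i\theta_i)\,\epsilon_i\,B_j(t_i\theta_i)x\bigr),\qquad j=\nu_i.
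\]
The operator $t_i\theta_i$ on $N$ is the restriction of $\vartheta_i$ to $M_0$, and is therefore locally nilpotent.
So $A_j(t_i\theta_i)$ and $B_j(t_i\theta_i)$ are bijective, and the result follows.
\end{proof}

\subsection{Constructing Dieudonn\'e modules}

We will need to reverse this procedure.
The point of the next lemma is that integrability and quasi-nilpotence then come for free.

\begin{lemma}
\label{lemma: automatic}
Let $N$ and $M$ be $C$-modules, either both torsion or both finite projective.
Suppose given linear maps $f\from N\to M$ and $v\from M\to N$ with $fv=p$ and $vf=p$, an isomorphism $\Phi\from\sigma^*N\to M$, a connection on $M$, and additive maps $\theta_i\from N\to N$.
Assume that \eqref{eqn: theta} and \eqref{eqn: intertwine} hold, and that
\begin{equation}
\label{eqn: square}
\theta_i\theta_l=pv\partial_i\partial_lf\qquad\text{for all }i,l\in I.
\end{equation}
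Then \eqref{eqn: FV} makes $M$ into a Dieudonn\'e module.
In the torsion case, $\Phi$ identifies $N$ with the descent of $M$.
\end{lemma}

Note that \eqref{eqn: intertwine} and \eqref{eqn: square} always hold if $\theta_i=v\partial_if$.

\begin{proof}
By reducing modulo powers of $p$, we may assume that we are in the torsion case.
Horizontality of $F$ and $V$ can be checked on the generators $1\otimes m$ and $\Phi(1\otimes x)$, where it amounts to \eqref{eqn: intertwine}.

For $i\neq l$, the commutator $K=[\partial_i,\partial_l]$ on $M$ is $C$-linear.
By \eqref{eqn: theta} and \eqref{eqn: square}, it satisfies
\[
K\Phi(1\otimes x)=p\,\Phi(t_i^{p-1}t_l^{p-1}\otimes vKfx).
\]
Thus $K(M)\subset p^rM$ implies $K(M)\subset p^{r+1}M$, and so $K=0$.

On $N/p$, the operator $\theta_i$ has square zero by \eqref{eqn: square}.
It also commutes with $t_i$ there, since \eqref{eqn: theta} implies \eqref{eqn: pLeibniz}.
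Lemma \ref{lemma: pth power} then shows that $\partial_i^{2p}=0$ on $M/p$, so the connection is quasi-nilpotent.
We also see that $t_i\theta_i$ is nilpotent on $N$, and hence that $\Phi(t^\nu\otimes N)\subset M_\nu$ for all $\nu$.
Since $\Phi$ is surjective, these inclusions are equalities.
\end{proof}

\section{\texorpdfstring{$p$}{p}-divisible groups and full faithfulness}
\label{sec: pdiv}

\subsection{The classification of $p$-divisible groups}

We take two theorems from the literature.
\begin{enumerate}
\item[(P1)] Over a perfect ring $A$, the Dieudonn\'e functor is an anti-equivalence between $p$-divisible groups and finite projective $W(A)$-modules with operators $F$ and $V$ whose composites are $p$. This is due to Gabber, see \cite[Theorem D]{Lau13}.
\item[(P2)] Over a quasiregular semiperfect ring $A$, the functor $G\mapsto\D(G)(A_{\rm crys}(A))$, from $p$-divisible groups to $A_{\rm crys}(A)$-modules with Frobenius, is fully faithful. This follows from \cite[Theorem 4.74]{ALB23}, together with the comparison of the prismatic and crystalline Dieudonn\'e functors in \cite[\S4.3]{ALB23}.
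\end{enumerate}
Since $A_{\rm crys}(A)$ is the universal $p$-complete divided power thickening of a semiperfect ring $A$, both can be read as statements about crystals.
The following consequence is known, but we include the deduction in order to have it for an arbitrary $p$-basis.

\begin{proposition}
\label{prop: pdiv}
The functor $\M$ is an anti-equivalence between $p$-divisible groups and projective Dieudonn\'e modules over $R$.
\end{proposition}

\begin{proof}
The perfection of $R$ is $R_\infty=R\otimes_{\F_p[t_i]}\F_p[t_i^{1/p^\infty}]$, which is faithfully flat over $R$.
Each of the rings $R_\infty\otimes_RR_\infty$ and $R_\infty\otimes_RR_\infty\otimes_RR_\infty$ has the form $R_\infty[x_a^{1/p^\infty}]/(x_a)$ for a family of variables $x_a$, and so is quasiregular semiperfect.
Now $p$-divisible groups satisfy faithfully flat descent.
By (P1) and (P2), it therefore suffices to show that morphisms of crystals in finite projective modules descend along $R\to R_\infty$.

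So take two such crystals on $\Spec R$, and a morphism $u$ between their restrictions to $R_\infty$ whose two pullbacks to $R_\infty\otimes_RR_\infty$ agree.
Let $B$ be a divided power thickening of an $R$-algebra, with $p$ nilpotent in $B$.
Choose lifts of the $t_i$ to $B$, and set $B_\infty=B\otimes_{\Z[t_i]}\Z[t_i^{1/p^\infty}]$.
This is faithfully flat over $B$, so the divided powers extend to it.
Thus $B_\infty$ and $B_\infty\otimes_BB_\infty$ are thickenings of algebras over $R_\infty$ and $R_\infty\otimes_RR_\infty$ respectively.
By flat descent, the value of $u$ on $B_\infty$ comes from a unique $B$-linear map $u_B$.

Given a morphism of thickenings $B\to B'$, and any choices of lifts, the compatibility of $u_B$ with $u_{B'}$ can be checked over the faithfully flat $B'$-algebra $B_\infty\otimes_BB'_\infty$.
It holds there because the two pullbacks of $u$ agree.
Hence the $u_B$ form the unique morphism of crystals descending $u$.
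\end{proof}

\begin{corollary}
\label{cor: quotient}
Let $P\to M$ be a surjection from a projective to a finite Dieudonn\'e module, with kernel $P'$.
Then the inclusion $P'\to P$ is induced by an isogeny of $p$-divisible groups, whose kernel $K$ is a finite group with $\M(K)\cong M$.
\end{corollary}

\begin{proof}
Choose $n$ with $p^nP\subset P'$.
By Lemma \ref{lemma: finite} and Proposition \ref{prop: pdiv}, the inclusion and the map $p^n\from P\to P'$ come from homomorphisms $g\from G_0\to G_1$ and $g'\from G_1\to G_0$ whose composites are both $p^n$.
So $g$ and $g'$ are epimorphisms, and their kernels are finite and finitely presented over $R$.

The fibres of the two kernels have upper semicontinuous orders, whose product is the order of $G_0[p^n]$.
These orders are therefore locally constant.
Since $R$ is reduced, $K=\ker g$ is locally free, and we conclude by (D2).
\end{proof}

\subsection{Full faithfulness for finite groups}

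For a homomorphism $R\to\kappa$ to an algebraically closed field, the Dieudonn\'e module of $G_\kappa$ is the base change of $\M(G)$ along the unique Frobenius-equivariant lift $C\to W(\kappa)$.

\begin{proposition}
\label{prop: ff}
The functor $\M$ is fully faithful on finite groups over $R$.
A complex $0\to H\to K\to G\to0$ of finite groups is exact if and only if the associated complex of Dieudonn\'e modules is exact.
\end{proposition}

\begin{proof}
Since $R$ is reduced, a homomorphism of finite groups vanishes if it does so on all geometric fibres.
Being an isomorphism can also be checked on geometric fibres.
So (D3) shows that $\M$ is faithful and reflects isomorphisms.

Let $u\from\M(H)\to\M(G)$ be a morphism.
By faithfulness, it suffices to realise $u$ Zariski locally.
We may therefore assume that $G$ and $H$ are the kernels of isogenies $G_0\to G_1$ and $H_0\to H_1$.
Let $E$ be the kernel of the surjection
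\[
\M(G_0)\oplus\M(H_0)\to\M(G),\qquad(x,y)\mapsto\bar x-u(\bar y).
\]
This is a projective Dieudonn\'e module by Lemma \ref{lemma: finite}.
It contains $E'=\M(G_1)\oplus\M(H_1)$, and $E/E'\subset\M(G)\oplus\M(H)$ is the graph of $u$.

By Proposition \ref{prop: pdiv} and Corollary \ref{cor: quotient}, we obtain a factorisation
\[
G_0\times H_0\to X\to G_1\times H_1
\]
in which the second map is an isogeny, whose kernel $K$ satisfies $\M(K)=E/E'$.
The first map restricts to homomorphisms $a\from G\to K$ and $b\from H\to K$, and these induce the two projections from the graph of $u$.
Thus $\M(b)$ is an isomorphism, hence so is $b$, and $u=\M(b^{-1}a)$.

Exactness of the given complex of groups can be checked on geometric fibres.
The associated complex of modules is a perfect complex over $C$, and every maximal ideal of $C$ contains $p$.
So it is exact if and only if its derived base change to every $W(\kappa)$ is exact.
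For finite modules, derived and ordinary base change to $W(\kappa)$ agree, by the first sentence of the proof of Lemma \ref{lemma: finite}.
The last assertion now follows from (D3).
\end{proof}

\section{The essential image}
\label{sec: image}

We can now state the main result.

\begin{theorem}
\label{theo: main}
Let $R$ be an $\F_p$-algebra with a $p$-basis.
Then $\M$ is an anti-equivalence between finite groups over $R$ and finite gauge-like Dieudonn\'e modules over $R$.
Both $\M$ and its quasi-inverse preserve short exact sequences.
\end{theorem}

By Lemma \ref{lemma: necessary} and Proposition \ref{prop: ff}, only essential surjectivity remains to be proved.
In view of Corollary \ref{cor: quotient}, the task is to write a gauge-like module, at least locally, as a quotient of a projective one.

\subsection{Lifting the connection}

\begin{lemma}
\label{lemma: AS}
Suppose that $R$ is a strictly henselian local ring.
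Let $E$ be a finitely generated $C$-module, and $\tau\from E\to E$ a $\sigma$-linear map.
Then $1-\tau$ maps $p^rE$ onto itself for all $r\geq0$.
\end{lemma}

\begin{proof}
We can lift $\tau$ to a finite free module surjecting onto $E$, so we may assume that $E$ is free, and then that $r=0$.
By $p$-completeness, it suffices to prove surjectivity modulo $p$.

In a basis, we have to solve an equation $x-Ax^{(p)}=b$, where $A$ is a square matrix over $R$ and $x^{(p)}$ is the vector of $p$th powers of the entries of $x$.
This equation defines an \'etale $R$-scheme.
Its closed fibre is non-empty, because an \'etale endomorphism of a vector group over a field is surjective.
It therefore has an $R$-point.
\end{proof}

\begin{proposition}
\label{prop: lift}
Suppose that $R$ is a strictly henselian local ring.
Then every finite gauge-like Dieudonn\'e module $M$ over $R$ is a quotient of a projective Dieudonn\'e module.
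\end{proposition}

\begin{proof}
Let $N,f,v,\Phi$ be as in \S\ref{sec: descent}.
By Proposition \ref{prop: first order}, we have
\begin{equation}
\label{eqn: fixed}
\partial_i\Phi(c\otimes x)=\Phi(\partial_ic\otimes x+ct_i^{p-1}\otimes v\partial_ifx)
\end{equation}
for all $c\in C$ and $x\in N$.

We first lift everything except the connection.
Since $\sigma^*N\cong M$, the module $N$ is finitely generated.
Choose surjections $a\from L\to N$ and $b\from T\to M$ from finite free $C$-modules.
Let $Q$ and $P$ be two copies of $L\oplus T$, and define
\begin{align*}
\tilde f&=1\oplus p\from Q\to P,&\tilde v&=p\oplus1\from P\to Q,\\
\alpha&=(a,vb)\from Q\to N,&\beta&=(fa,b)\from P\to M.
\end{align*}
Then $\alpha$ and $\beta$ are surjective, and we have $\beta\tilde f=f\alpha$ and $\alpha\tilde v=v\beta$.

Now $\beta$ and $\Phi(\sigma^*\alpha)$ are surjections onto $M$ from free modules of the same rank over the local ring $C$.
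Fix a minimal system of generators $m_1,\ldots,m_s$ of $M$.
Each of the two free modules has a basis mapping to $m_1,\ldots,m_s,0,\ldots,0$.
Matching these bases gives an isomorphism
\[
\tilde\Phi\from\sigma^*Q\isomto P,\qquad\beta\tilde\Phi=\Phi(\sigma^*\alpha).
\]

Next we lift the connection.
Let $P'=\ker\beta$, which is finite free by Lemma \ref{lemma: finite}, and set $E=\Hom_C(P,P')$.
For $i\in I$, let $\mathcal L_i$ be the set of additive maps $D\from P\to P$ such that
\[
D(cy)=\partial_i(c)y+cDy,\qquad\beta D=\partial_i\beta.
\]
Since $P$ is free, $\mathcal L_i$ is non-empty, and it is a torsor under $E$.
For $D\in\mathcal L_i$, define $\mathcal T_i(D)\from P\to P$ by
\[
\mathcal T_i(D)\tilde\Phi(c\otimes x)=\tilde\Phi(\partial_ic\otimes x+ct_i^{p-1}\otimes\tilde vD\tilde fx).
\]
This is well defined by \eqref{eqn: chain}, because $\tilde vD\tilde f(c'x)=p\partial_i(c')x+c'\,\tilde vD\tilde fx$ for $c'\in C$.
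It clearly satisfies the Leibniz rule.
Moreover $\alpha\tilde vD\tilde f=v\partial_if\alpha$, so \eqref{eqn: fixed} gives $\beta\mathcal T_i(D)=\partial_i\beta$.
Hence $\mathcal T_i$ maps $\mathcal L_i$ to itself.
This is the only place where we use that $M$ is gauge-like.

For $h\in E$, we have $\mathcal T_i(D+h)=\mathcal T_i(D)+\tau_i(h)$, where
\[
\tau_i(h)=t_i^{p-1}\,\tilde\Phi\,\sigma^*(\tilde vh\tilde f)\,\tilde\Phi^{-1}
\]
defines a $\sigma$-linear endomorphism of $E$.
Starting from any $D_i\in\mathcal L_i$, Lemma \ref{lemma: AS} provides $h_i\in E$ such that
\[
h_i-\tau_i(h_i)=\mathcal T_i(D_i)-D_i.
\]
Then $\tilde\partial_i=D_i+h_i$ is a fixed point of $\mathcal T_i$.

If $I$ is infinite, we must also arrange that $\tilde\partial_iy$ tends to $0$ for each $y\in P$, as $i$ leaves the finite subsets of $I$.
Fix a basis of $P$.
Its image in $M$ is killed by almost all $\partial_i$, so we may choose almost all $D_i$ to kill this basis.
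Then the $D_i$ tend to $0$ pointwise, and hence so do the $\mathcal T_i(D_i)$.
As $P'\supset p^nP$ for some $n$, it follows that $\mathcal T_i(D_i)-D_i$ tends to $0$ in the $p$-adic topology of $E$.
By Lemma \ref{lemma: AS}, we may therefore choose the $h_i$ to tend to $0$.

The $\tilde\partial_i$ thus form a connection on $P$.
Being fixed by $\mathcal T_i$ means that they satisfy \eqref{eqn: theta} with $\theta_i=\tilde v\tilde\partial_i\tilde f$.
By Lemma \ref{lemma: automatic}, $P$ is a projective Dieudonn\'e module, and by construction $\beta\from P\to M$ is a morphism of Dieudonn\'e modules.
\end{proof}

\subsection{Proof of Theorem \ref{theo: main}}

Let $M$ be a finite gauge-like Dieudonn\'e module over $R$, killed by $p^n$.
Let $R'$ be a strict henselisation of $R$ at a prime ideal, and write it as a filtered colimit of \'etale $R$-algebras $R_\lambda$.
Denote by $C'$ and $C_\lambda$ the corresponding lifts, so that $C'/p^n$ is the colimit of the $C_\lambda/p^n$.

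The module $M\otimes_CC'$ is finite.
Its descent is $N\otimes_CC'$, so its defect vanishes by linearity, and it is gauge-like.
Proposition \ref{prop: lift} and Corollary \ref{cor: quotient} then give a finite group $G'$ over $R'$, killed by $p^n$, and an isomorphism $\M(G')\cong M\otimes_CC'$.

By finite presentation, $G'$ comes from a finite group $G_\lambda$ over some $R_\lambda$, again killed by $p^n$.
After increasing $\lambda$, the isomorphism comes from an isomorphism of modules
\[
u\from\M(G_\lambda)\to M\otimes_CC_\lambda.
\]
The failure of $u$ to commute with $F$, $V$ and the $\partial_i$ is measured by linear maps on finitely generated modules.
Almost all of these maps are zero, and all of them vanish over $C'$.
So, for $\lambda$ large enough, $u$ is an isomorphism of Dieudonn\'e modules.

By quasi-compactness, there is therefore a faithfully flat \'etale $R$-algebra over which $M$ is the Dieudonn\'e module of a finite group.
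Proposition \ref{prop: ff} applies to all \'etale $R$-algebras, so the descent datum on the module induces one on the group.
This descent datum is effective, and gives a finite group $G$ over $R$.
By \'etale descent for morphisms of modules, we have $\M(G)\cong M$. \qed

\begin{corollary}
\label{cor: global}
Let $S$ be an $\F_p$-scheme covered by open affines whose rings have $p$-bases.
Then $\D$ is fully faithful on finite groups over $S$.
A Dieudonn\'e crystal on $S$ lies in its essential image if and only if its restriction to each member of the covering is finite and gauge-like.
In particular, for finite crystals, being gauge-like does not depend on the covering, the $p$-bases or their lifts.
\end{corollary}

\begin{proof}
Finite groups and crystals both satisfy Zariski descent, and every open affine in a member of the covering has a $p$-basis.
So this follows from Theorem \ref{theo: main}.
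\end{proof}

\section{Extensions and truncated Barsotti--Tate groups}
\label{sec: ext}

\subsection{Extensions}

We begin with the example mentioned in the introduction.

\begin{example}
\label{exa: cartier}
Let $\omega=\sum_ia_i\,{\rm d}t_i\in\Omega^1_R$ be a closed form.
Define a Dieudonn\'e module $M=Rm_0\oplus Rm_1$ by
\begin{align*}
F(1\otimes m_0)&=m_0,&Vm_0&=0,&\partial_im_0&=0,\\
F(1\otimes m_1)&=0,&Vm_1&=1\otimes m_1,&\partial_im_1&=a_im_0.
\end{align*}
This is an extension of $\M(\mu_p)$ by $\M(\Z/p)$.
On a module killed by $p$, formula \eqref{eqn: Delta} reads $\Delta_i(t^\nu\otimes m)=-t^\nu\otimes\partial_im$.
It follows that $\partial_i^p$ and $F\Delta_iV$ both kill $Rm_0$, and that
\[
\partial_i^p(cm_1)=c\,\partial_i^{p-1}(a_i)m_0,\qquad F\Delta_iV(cm_1)=-c\,a_i^pm_0
\]
for $c\in R$.
So $M$ comes from a finite group if and only if $\partial_i^{p-1}a_i+a_i^p=0$ for all $i$.
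This is Cartier's criterion for $\omega$ to be locally logarithmic.
It fails for $\omega={\rm d}t_i$, so every finite Dieudonn\'e module comes from a group only when $R$ is perfect.
\end{example}

In general, let $M$ and $M'$ be finite gauge-like Dieudonn\'e modules, with descents $N$ and $N'$.
Write $\Ext^1(M,M')$ for the group of extensions in the abelian category of torsion Dieudonn\'e modules.
Given such an extension, each component $\epsilon_i$ of its defect vanishes on $N'$ and takes values in $N'$.
Since $f\epsilon_i=0$ and $\epsilon_iv=0$, it induces a map
\[
N/vM\to\ker(f\from N'\to M').
\]
As $N$ is finitely generated, almost all of these maps are zero.

\begin{theorem}
\label{theo: ext}
Let $G$ and $H$ be finite groups over $R$, and set $M'=\M(G)$ and $M=\M(H)$.
Then the defect gives an exact sequence
\[
0\to\Ext^1(G,H)\to\Ext^1(M,M')\overset{\epsilon}{\longrightarrow}\bigoplus_{i\in I}\Hom_C\bigl(N/vM,\ \ker(f\from N'\to M')\bigr).
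\]
If $R$ is Noetherian and strictly henselian, then $\epsilon$ is surjective.
\end{theorem}

\begin{proof}
The map $\epsilon$ commutes with direct sums, pullbacks and pushouts of extensions, so it is additive.
An extension of finite modules is finite, and by Proposition \ref{prop: first order} it is gauge-like if and only if it lies in the kernel of $\epsilon$.
Exactness therefore follows from Theorem \ref{theo: main}.

Now suppose that $R$ is Noetherian and strictly henselian.
Let $(\epsilon_i)$ be an element of the last group, viewed as a family of maps $N\to N'$.
The ring $C$ is Noetherian, so $\Hom_C(M,M')$ is finitely generated.
By Lemma \ref{lemma: AS}, we can find $h_i\in\Hom_C(M,M')$ such that
\[
h_i-t_i^{p-1}\Phi'\sigma^*(vh_if)\Phi^{-1}=t_i^{p-1}\Phi'\sigma^*(\epsilon_i)\Phi^{-1},
\]
and we take $h_i=0$ whenever $\epsilon_i=0$.

Equip $N'\oplus N$ and $M'\oplus M$ with the direct sums of the maps $f$, $v$ and $\Phi$.
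View $\epsilon_i$ and $h_i$ as endomorphisms of these direct sums, and give $M'\oplus M$ the connection $\tilde\partial_i=\partial_i+h_i$.
The above equation then says that \eqref{eqn: theta} holds with
\[
\theta_i=v\tilde\partial_if+\epsilon_i.
\]
Since $f\epsilon_i$, $\epsilon_iv$ and $\epsilon_i\epsilon_l$ all vanish, \eqref{eqn: intertwine} and \eqref{eqn: square} hold as well.
By Lemma \ref{lemma: automatic}, we obtain an extension of $M$ by $M'$ with defect $(\epsilon_i)$.
\end{proof}

\subsection{Truncated Barsotti--Tate groups}

Call a Dieudonn\'e module \emph{truncated of level $n$} if it is finite projective over $C/p^n$.
For $n=1$, we also require that $\ker F={\rm im}\,V$ on every geometric fibre.
For such modules, the essential image has a description which does not involve the operators $\Delta_i$.

\begin{corollary}
Let $M$ be a truncated Dieudonn\'e module of level $n\geq1$ over $R$.
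The following are equivalent:
\begin{enumerate}
\item $M$ is the Dieudonn\'e module of a truncated Barsotti--Tate group of level $n$;
\item \'etale locally on $\Spec R$, the module $M$ is the reduction of a truncated Dieudonn\'e module of level $n+1$;
\item $M$ is gauge-like.
\end{enumerate}
\end{corollary}

\begin{proof}
Truncation from level $n+1$ to level $n$ is a smooth surjective morphism between the stacks of truncated Barsotti--Tate groups, by \cite[Th\'eor\`eme 4.4]{Ill85}.
It therefore has sections \'etale locally, so (1) implies (2).

If $M=\tilde M/p^n$ with $\tilde M$ truncated of level $n+1$, then \eqref{eqn: killed} shows that $\partial_i^p-F\Delta_iV$ maps $\tilde M$ into $p^n\tilde M$.
So (2) implies (3).

Finally, if (3) holds, then Theorem \ref{theo: main} gives a finite group $G$, killed by $p^n$, with $\M(G)\cong M$.
Being a truncated Barsotti--Tate group of level $n$ can then be checked on geometric fibres, where it follows from (D3).
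\end{proof}

\end{document}
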